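\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\rnn}{\rr^{N+1}}
\newcommand{\pmx}{p_{\max}}
\newcommand{\pmn}{p_{\min}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\gm}{\gamma}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatornamewithlimits{osc}}

\begin{document}
\title[Anisotropic Equations in Non-Divergence Form]
{Local H\"older Continuity of Solutions to Anisotropic
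$p$-Laplacian Type Equations in Non-Divergence Form,
for Arbitrary Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anisotropic $p$-Laplacian, Non-divergence form, Elliptic,
Parabolic, H\"older continuity}
\subjclass[2020]{Primary: 35B65, 35J70, 35K65, 35K67; Secondary: 35D40}
\begin{abstract}
The Krylov--Safonov H\"older estimate is proved for elliptic and
parabolic anisotropic $p$-Laplacian type equations in non-divergence
form, with measurable coefficients. No restriction is placed on the
exponents $p_j>1$, although the strong minimum principle fails.
The method also applies to equations in divergence form whose $j$-th
coefficient is continuous in $x_j$ and only measurable in the other
independent variables.
\end{abstract}
\maketitle

\section{Introduction}
Let $E\subset\rr^N$ be open, let $E_T=E\times(0,T)$, and let
$p_1,\dots,p_N>1$. We study the equations in non-divergence form
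\begin{equation}\label{eq}
u_t-\sum_{i,j=1}^N a_{ij}(x,t)\,|u_{x_i}|^{\frac{p_i-2}2}
|u_{x_j}|^{\frac{p_j-2}2}u_{x_ix_j}=B(x,t,u,Du)\quad\text{ in }E_T.
\end{equation}
All that is required of the symmetric matrix $(a_{ij})$ and of $B$ is
\begin{equation}\label{struct}
\lambda I\le(a_{ij})\le\Lambda I,\qquad
|B|\le K+L\sum_{j=1}^N|u_{x_j}|^{p_j},
\end{equation}
for constants $0<\lambda\le\Lambda$ and $K,L\ge0$. Elliptic equations
are included by taking $u$ independent of $t$. The model is
\begin{equation}\label{proto}
u_t=\sum_{j=1}^Na_j(x,t)\big(|u_{x_j}|^{p_j-2}u_{x_j}\big)_{x_j},
\end{equation}
with measurable $a_j$ lying between two positive constants.

Solutions are defined through the extremal inequalities implied by
\eqref{eq}--\eqref{struct}. For $\vp\in C^2$ let $S[\vp]$ be the
matrix with entries
$|\vp_{x_i}|^{\frac{p_i-2}2}|\vp_{x_j}|^{\frac{p_j-2}2}\vp_{x_ix_j}$,
an entry being zero if $\vp_{x_i}\vp_{x_j}=0$. Set
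\[
\Pp_L\vp=\vp_t-\Mm(S[\vp])+L\sum_{j=1}^N|\vp_{x_j}|^{p_j},\qquad
\Mm(S)=\min_{\lambda I\le A\le\Lambda I}\tr(AS).
\]
Let $p_j'=p_j/(p_j-1)$ and fix any $m>\max\{2,p_1',\dots,p_N'\}$.
Call $\vp$ \emph{admissible} at $\bar z=(\bar x,\bar t)$ if, near $\bar z$,
\begin{equation}\label{adm}
\vp(x,t)=\psi\big((x_j)_{j\in J},t\big)-\sum_{j\notin J}c_j|x_j-\bar x_j|^m,
\end{equation}
where $J\subset\{1,\dots,N\}$, $c_j>0$, $\psi\in C^2$, and
$\psi_{x_j}(\bar z)\ne0$ for all $j\in J$. A lower semicontinuous
function $v$ is a \emph{supersolution with constants} $(K,L)$ if
\[
\Pp_L\vp(\bar z)\ge-K
\]
whenever $\vp$ is admissible at $\bar z$ and $v-\vp$ has a local
minimum at $\bar z$. A continuous function $u$ is a \emph{solution} to
\eqref{eq}--\eqref{struct} if both $u$ and $-u$ are supersolutions with
constants $(K,L)$. By the data we mean $\{N,p_j,\lambda,\Lambda,m\}$,
and $\pmn$, $\pmx$ are the least and the largest of $p_1,\dots,p_N$.

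For $M=\|u\|_{\infty,E_T}>0$, the intrinsic distance between
$z=(x,t)$ and $z'=(x',t')$ is
\[
d(z,z')=\max\Big\{\frac{|t-t'|}{M^2},\
\max_{1\le j\le N}\Big(\frac{|x_j-x_j'|}{M}\Big)^{p_j}\Big\}.
\]
For a compact set $\mathcal K\subset E_T$, let
${\bf p}\text{-}\dist(\mathcal K;\Gamma)$ be the $d$-distance from
$\mathcal K$ to the parabolic boundary $\Gamma$ of $E_T$.

\begin{theorem}\label{T1}
Let $p_1,\dots,p_N>1$ be arbitrary, and let $u$ be a bounded solution to
\eqref{eq}--\eqref{struct}. There is $\alpha\in(0,1)$, depending only
on the data and $LM$, such that for every compact $\mathcal K\subset E_T$
and all $z,z'\in\mathcal K$,
\[
|u(z)-u(z')|\le4M\Big(\frac{d(z,z')}{R}\Big)^{\alpha},\qquad
R=\min\Big\{{\bf p}\text{-}\dist(\mathcal K;\Gamma),\frac1{KM}\Big\}.
\]
\end{theorem}

The proof also applies to equations in divergence form
\begin{equation}\label{div}
u_t=\sum_{j=1}^N\big(a_j(x,t,u)|u_{x_j}|^{p_j-2}u_{x_j}\big)_{x_j}
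\quad\text{ in }E_T.
\end{equation}
Here the $a_j$ are Borel functions on $\rr^{N+2}$ satisfying
\begin{equation}\label{divstruct}
\begin{gathered}
0<C_o\le a_j\le C_1,\qquad |a_j(x,t,u)-a_j(x,t,u')|\le L|u-u'|,\\
|a_j(x+se_j,t,u)-a_j(x,t,u)|\le\omega(|s|),
\end{gathered}
\end{equation}
with $\omega$ non-decreasing and $\omega(0+)=0$. A bounded function
$u$ with $u_{x_j}\in L^{p_j}_{\rm loc}$ is a weak solution if
\eqref{div} holds in the sense of distributions. It is a weak
supersolution if \eqref{div} holds with $\ge$.

\begin{theorem}\label{T2}
Let $p_1,\dots,p_N>1$ be arbitrary. Every bounded weak solution to
\eqref{div}--\eqref{divstruct} has a locally H\"older continuous
representative. The exponent depends only on $\{N,p_j,C_o,C_1\}$ and $LM$.
\end{theorem}

\begin{remark}
If all $p_j\ge2$, viscosity solutions in the usual sense are solutions
in the sense above, since fewer test functions are used here. For
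any $p_j>1$, so are $C^1$ solutions of \eqref{proto} with $C^1$ fluxes
$|u_{x_j}|^{p_j-2}u_{x_j}$. Indeed, if \eqref{adm} touches $u$ from below
and $j\notin J$, the $x_j$-derivative of the $j$-th flux is non-negative
at $\bar z$, because $m>p_j'$.
\end{remark}

\begin{remark}
Let $K=0$. Letting $R\to\infty$ shows that bounded solutions in
$\rr^N\times(-\infty,0)$, and in particular bounded entire solutions of
the elliptic equation, are constant.
\end{remark}

\begin{remark}\label{R:dead}
Let $p_1<p_2$ and $b=p_2/(p_2-p_1)$. Let $f$ solve
\[
(|f'|^{p_1-2}f')'+b^{p_2-1}(b-1)(p_2-1)f^{p_2-1}=0,\qquad f(0)=1,\quad f'(0)=0.
\]
Then $(x_2)_+^bf(x_1)$ is a stationary solution of \eqref{proto}, with
$a_j=1$, near the origin. It is positive for $x_2>0$ and zero for
$x_2\le0$. Thus positivity on half of a cube does not imply
positivity at its center, however small $p_2-p_1$ is.
\end{remark}

\begin{remark}
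The proof uses compactness, and gives no explicit value of $\alpha$.
Nothing is claimed for \eqref{div} when $a_j$ is only measurable in $x_j$.
\end{remark}

\section{Novelty and Significance}
When all $p_j=2$, the H\"older estimate is due to Krylov and Safonov
\cite{KS}. For anisotropic elliptic operators with regular
coefficients, Lipschitz estimates are in \cite{M,De,BB}. For measurable
coefficients in non-divergence form, the closest result we know is that
of Byun and Kim \cite{BK}. They prove an intrinsic Harnack inequality
for elliptic equations, and with it H\"older continuity, in an explicit
range of the $p_j$. They also show that, for the model operator with
constant coefficients, their range is sharp for the Harnack inequality.
Theorem~\ref{T1} shows that H\"older continuity requires no such
restriction. It covers parabolic equations as well, and degenerate and
singular directions may occur together.

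For parabolic equations in divergence form, a Harnack inequality for
the model equation is proved in \cite{CMV} in a restricted range of
exponents. Continuity for arbitrary exponents is recorded as open in
\cite{CGS}, in connection with the anisotropic Trudinger equation.
Theorem~\ref{T2} allows coefficients that depend on $u$ and are partly
measurable. It applies, for example, to $a_j=u^{2-p_j}$ on any open set
where $u$ lies between two positive constants.

Our starting point is the argument of DiBenedetto, Gianazza and Vespri
\cite{DGV} for elliptic equations in divergence form. In boxes with
edges $k\rho^{1/p_j}$, a DeGiorgi type lemma holds at the level $k$,
with constants independent of $k$. One then adds the measures of
the sets lying between $q$ consecutive levels, with $q$ fixed by the
data. In \cite{DGV} all the levels are treated in one box, and this
leads to the condition $q(\pmx-\pmn)\le1$. We give each level its own
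boxes. The condition disappears, but one only learns that a
supersolution is positive on \emph{some} small box. By
Remark~\ref{R:dead}, the position of this box cannot be prescribed.

The remaining step is in Section~\ref{S:zeros}. If the oscillation did
not decay, a blow-up would produce two entire supersolutions, the limits
of $u-\inf u$ and $\sup u-u$, with a common zero. A zero spreads in the
direction with the least exponent. After translating along that
direction and passing to limits, it spreads in the next one, and so on.
In the end both functions vanish identically, which the first step forbids.

Several tools are borrowed. Flat test functions for singular equations
are used in \cite{OS}. Lemma~\ref{L:DG} follows the method of sliding
paraboloids of \cite{Ca,S,W}; for anisotropic elliptic equations see
\cite{BK}. Intermediate value lemmas are proved by compactness, for
instance, in \cite{GIMV}. The covering in Lemma~\ref{L:cluster} is in
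the spirit of \cite{KS}, the barriers are of Hopf's type, and taking
limits of translates is a standard device of topological dynamics.

\section{Preliminaries and Intrinsic Geometry}
We treat time as one more coordinate, and write $x_0=t$ and $p_0=2$. For
$k,\rho>0$ set
\[
T_{k,\rho}(x,t)=\big(k\rho^{\frac1{p_1}}x_1,\dots,
k\rho^{\frac1{p_N}}x_N,\,k^2\rho\,t\big),\qquad
Q_{k,\rho}=T_{k,\rho}\big((-1,1)^{N+1}\big),
\]
and $Q_\rho=Q_{1,\rho}$. If $v$ is a supersolution with constants
$(K,L)$, a direct calculation shows that
\begin{equation}\label{scale}
k^{-1}v(\bar z+T_{k,\rho}\,\cdot)\ \text{ is a supersolution with constants }
(k\rho K,\,kL).
\end{equation}
Constants are supersolutions, and so is the minimum of two supersolutions.

For fixed $k$, the translates of $Q_{k,\rho}$ are the balls of a
doubling quasi-metric. Hence the Lebesgue differentiation theorem and
the Vitali covering lemma hold for them, with constants independent of $k$.

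\subsection{Limits of Supersolutions}
Let $X$ be the set of lower semicontinuous functions
$v:\rnn\to[0,1]$. A function given on an open set is extended by zero.
We write $v_n\to v$ for epi-convergence: for each $z$,
\[
\liminf v_n(z_n)\ge v(z)\ \text{ for every }z_n\to z,\qquad
v_n(z_n)\to v(z)\ \text{ for some }z_n\to z.
\]
With this convergence $X$ is a compact metrizable space
\cite[Theorems~7.6 and~7.58]{RW}, and each translation is a
homeomorphism of $X$. The following facts are immediate from the
definition. The condition $v(z)=0$, for a given $z$, is closed. If
$v_n\ge c$ in a fixed open set, then $v\ge c$ there. If $v>g$ on a compact
set, with $g$ continuous, then $v_n>g$ there for large $n$.

Fix $\ell\ge0$; eventually $\ell=LM$. For $\ep\ge0$ and $\Omega$ open, let
$\V_\ep(\Omega)$ be the set of $v\in X$ that are supersolutions in
$\Omega$ with constants $(\ep,\ell)$, and let $\V_0=\V_0(\rnn)$.
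From now on $\ell$ is counted among the data. Unless stated otherwise,
$\gm$ denotes constants depending only on the data. By \eqref{scale},
for $k,\rho\in(0,1]$,
\begin{equation}\label{inv}
v\in\V_\ep(\bar z+T_{k,\rho}\Omega)\quad\Longrightarrow\quad
\min\{1,k^{-1}v(\bar z+T_{k,\rho}\,\cdot)\}\in\V_\ep(\Omega).
\end{equation}

\begin{lemma}\label{L:stab}
Every limit point of a sequence $v_n\in\V_{1/n}(Q_n)$ belongs to $\V_0$.
\end{lemma}
\begin{proof}
Let $v$ be the limit of a subsequence. Let $\vp$ be admissible at
$\bar z$, and let $v-\vp$ have a local minimum there. Subtracting
$\sum_{j=0}^N|x_j-\bar x_j|^m$ from $\vp$ makes the minimum strict,
and changes neither admissibility nor $\Pp_\ell\vp(\bar z)$. Then
$v_n-\vp$ has local minima at points $z_n\to\bar z$. The function $\vp$
is admissible at all points near $\bar z$, possibly with a larger $J$.
For $j\notin J$, the only entry in the $j$-th row of $S[\vp]$ that can be
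non-zero is a multiple of $|x_j-\bar x_j|^{(m-1)(p_j-1)-1}$. This exponent is
positive, since $m>p_j'$. Hence $\Pp_\ell\vp$ is continuous near
$\bar z$, and we may pass to the limit in $\Pp_\ell\vp(z_n)\ge-1/n$.
\end{proof}

\subsection{A Basic Inequality}
Let $G=c+\sum_{j=0}^Ng_j(x_j)$, where each $g_j$ is either $-x_j$, or
$-A_j|x_j-y_j|^m$ with $A_j>0$. For $j\ge1$ let
$h_j=|g_j'|^{p_j-2}|g_j''|$. Thus $h_j=0$ in the first case, while in the second
\begin{equation}\label{hj}
h_j=m^{p_j-1}(m-1)A_j^{p_j-1}|x_j-y_j|^{(m-1)(p_j-1)-1},
\end{equation}
which we use as the definition also at $x_j=y_j$.

\begin{lemma}\label{L:test}
Let $v\in\V_0$ and $\vp=\kappa(e^{\beta G}-1)$, with $\kappa,\beta>0$.
At a local minimum of $v-\vp$, with $\eta=\kappa\beta e^{\beta G}$,
\begin{equation}\label{basic}
0\le\eta g_0'-\sum_{j=1}^N\eta^{p_j-1}
\big[(\lambda\beta-\ell\eta)|g_j'|^{p_j}-\Lambda h_j\big].
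\end{equation}
\end{lemma}
\begin{proof}
Let $\bar z$ be the point of minimum, and let
$J=\{j\ge1:g_j'(\bar x_j)\ne0\}$. For the other $j\ge1$ one has
$y_j=\bar x_j$. Let $\psi$ be obtained from $\vp$ by deleting these $g_j$.
For large $c_j$, the function \eqref{adm} is admissible and touches
$\vp$ from below at $\bar z$. Its matrix $S$ at $\bar z$ is
\[
\frac\beta\eta\,\zeta\otimes\zeta-\diag(\eta^{p_j-1}h_j),\qquad
\zeta_j=|\eta g_j'|^{\frac{p_j}2}\operatorname{sign}g_j'.
\]
Since $\Mm$ is superadditive, \eqref{basic} follows.
\end{proof}

\section{DeGiorgi Type Lemmas}\label{S:DG}
\begin{lemma}\label{L:DG}
There are $\nu,\delta\in(0,\frac12)$, depending only on the data, such
that if $v\in\V_1(Q_1)$ and $|[v<1]\cap Q_1|\le\nu|Q_1|$, then
$v\ge\delta$ in $Q_\delta$.
\end{lemma}
\begin{proof}
Set
\[
\Psi(x)=\sum_{j=1}^N\frac{|x_j|^{p_j'}}{p_j'},\qquad
a=\min_{1\le j\le N}\frac{4^{-p_j'}}{p_j'},\qquad
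\gm_o=1+\ell N+\Lambda\sum_{j=1}^N(p_j'-1).
\]
Fix $r\in(0,\frac14)$ such that $r+\Psi+\gm_or<a$ on $[-2r,2r]^N$.
Assume that $v(\bar z)<r$ at some $\bar z=(\bar x,\bar t)\in(-r,r)^{N+1}$.
It suffices to bound $|[v\le a]\cap Q_1|$ from below by a positive
constant depending only on the data.

\smallskip\noindent\emph{Regularization.} For small $\ep>0$ let
\[
w(z)=\min_{z'}\Big\{v(z')+\frac1\ep\sum_{j=0}^N|x_j-x_j'|^m\Big\}.
\]
This function is locally semiconcave, and increases to $v$ as
$\ep\downarrow0$. By Alexandrov's theorem, at almost every point $w$ has a
second order expansion, and its gradient, where defined, has the
corresponding first order expansion. Call such points regular. We claim that
\begin{equation}\label{ae}
\Pp_\ell w\ge-1\quad\text{ at the regular points of }[-\tfrac12,\tfrac12]^{N+1}.
\end{equation}
Let $z$ be such a point, let $z'\in Q_1$ realize the minimum, and let
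$J=\{j\ge1:w_{x_j}(z)\ne0\}$. Then $x_j'=x_j$ for $j\notin J\cup\{0\}$.
For $\xi\in\rnn$, let $\hat\xi$ be $\xi$ with these coordinates replaced by
zero. Using $z'+\xi$ as a competitor for $w(z+\hat\xi)$ gives
\[
v(z'+\xi)-v(z')\ge w(z+\hat\xi)-w(z)-\frac1\ep\sum_{j\notin J\cup\{0\}}|\xi_j|^m.
\]
Replace $w(z+\hat\xi)$ by its Taylor polynomial minus $\sigma|\hat\xi|^2$.
This yields an admissible function touching $v$ from below at $z'$, and
$\sigma\downarrow0$ gives \eqref{ae}.

\smallskip\noindent\emph{The contact set.} For
$(y,t)\in(-\frac14,\frac14)^N\times(-\frac12,\frac12)$ consider the
Lipschitz function
\[
\mu(y,t)=\min\big\{w(x,t)+\Psi(x-y):\ x\in[-\tfrac12,\tfrac12]^N\big\}.
\]
Let $\Sigma$ be the $\sigma$-compact set of those $(x,t)$ for which $x$
realizes the minimum for some $(y,t)\in[\mu<a]$. Then
$\Sigma\subset[w\le a]$, and such an $x$ is interior, by the choice of $a$.
The semiconcave function $w(\cdot,t)$ is touched from below at $x$ by a
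$C^1$ function. Hence it is differentiable there, and
\[
y_j=Y_j(x,t):=x_j+|w_{x_j}|^{p_j-2}w_{x_j},\qquad |w_{x_j}|\le1.
\]
The Borel map $\Phi(x,t)=(Y(x,t),t)$ takes $\Sigma$ onto $[\mu<a]$.

Let $\Sigma_J$ be the part of $\Sigma$ where $\{j\ge1:w_{x_j}\ne0\}=J$. On
$\Sigma_J$, the map $\Phi$ leaves $t$ and the $x_j$ with $j\notin J$
unchanged. Freeze these variables. As a function of the remaining ones,
$x_J$, the function $w$ is semiconcave, and is touched from below at each point of
$\Sigma_J$ by a $C^2$ function. So its gradient, and hence
$Y_J=(Y_j)_{j\in J}$, has a finite pointwise Lipschitz constant at
each point of the slice of $\Sigma_J$. The slice is therefore a countable
union of measurable sets on which $Y_J$ is Lipschitz \cite[3.1.8]{F}.
The area formula on slices and Fubini's theorem give
\begin{equation}\label{area}
|\Phi(A)|\le\iint_A\Big|\det\frac{\partial Y_J}{\partial x_J}\Big|\,dx\,dt
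\quad\text{ for all Borel sets }A\subset\Sigma_J.
\end{equation}
The determinant is $1$ if $J$ is empty. In particular, $\Phi$ maps null
sets to null sets.

At a regular point of $\Sigma_J$, let $S$ be the $J\times J$ block of
$S[w]$, and let $H=\diag(p_j'-1)_{j\in J}$. One has
$|\Psi_{x_j}|^{p_j-2}\Psi_{x_jx_j}=p_j'-1$ wherever $x_j\ne0$. Hence the second order
condition for a minimum reads $S+H\ge0$, and \eqref{ae} gives
$\lambda\tr(S+H)\le w_t+\gm_o$. Therefore
\begin{equation}\label{jac}
w_t\ge-\gm_o,\qquad
0\le\det\frac{\partial Y_J}{\partial x_J}
=\det(S+H)\prod_{j\in J}(p_j-1)\le\gm\big(1+(w_t)_+\big)^N.
\end{equation}

\smallskip\noindent\emph{Conclusion.} Almost every $(y,t)\in[\mu<a]$ is a
point of differentiability of $\mu$ and the image of a regular point
$(x,t)\in\Sigma$. At such a point $\mu_t(y,t)=w_t(x,t)$, since
$w(x,\cdot)+\Psi(x-y)$ touches $\mu(y,\cdot)$ from above. Thus
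$\partial_t\min\{\mu,a\}\ge-\gm_o$ almost everywhere. For $y\in(-r,r)^N$,
\[
\mu(y,\bar t)\le v(\bar z)+\Psi(\bar x-y)<a-\gm_or.
\]
Hence $0\le\mu<a$ in $P=(-r,r)^N\times(\bar t-r,\bar t)$. The
non-negative function $\mu_t+\gm_o$ has average at most $a/r+\gm_o$
over $P$. So $\mu_t\le2(a/r+\gm_o)$ on at least half of $P$. By
\eqref{area} and \eqref{jac},
\[
\tfrac12|P|\le\gm|\Sigma|\le\gm\,|[w\le a]\cap Q_1|.
\]
As $\ep\downarrow0$, the sets $[w\le a]$ decrease to $[v\le a]$.
\end{proof}

\begin{lemma}\label{L:jump}
Let $v\in\V_0$ take no values in $(0,\delta)$, and let $v(0)>0$. Then
$v>0$ in $[t>0]$.
\end{lemma}
\begin{proof}
Let $G$ be as in Lemma~\ref{L:test}. Suppose that $v(z)=G(z)=0$, and that
near $z$ the set $[G>0]$ is contained in the open set $U=[v>0]$. For every
$\beta>0$, the function $(e^{\beta G}-1)/\beta$ then touches $v$ from
below at $z$, with $\eta=1$. Letting $\beta\to\infty$ in \eqref{basic} we obtain
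\begin{equation}\label{normal}
g_1'=\dots=g_N'=0,\quad\text{ and hence }\quad g_0'\ge0,\qquad\text{ at }z.
\end{equation}

Let $(\bar x,\bar t)\in U$. Choose $\tau>0$ so that $U$ contains the
segment $\{\bar x\}\times[\bar t-\tau,\bar t+\tau]$, and set
\[
G_r=1-\Big|\frac{t-\bar t}\tau\Big|^m-\sum_{j=1}^N\Big|\frac{x_j-\bar x_j}r\Big|^m.
\]
Then $[G_r\ge0]\subset U$ for small $r$. If this failed for some first value
of $r$, then $[G_r>0]\subset U$, and $v$ would have a zero on $[G_r=0]$.
By \eqref{normal} this zero lies on the segment, which is impossible.
Thus $U\supset\rr^N\times\{\bar t\}$, and so $U=\rr^N\times I$ for an open set
$I\ni0$. If the component of $I$ containing $0$ had a finite right endpoint
$t_*$, the function $G=t_*-t-\sum_{j=1}^N|x_j|^m$ would violate
\eqref{normal} at $(0,t_*)$.
\end{proof}

Call a box $Q=\bar z+Q_{k,\rho}$ \emph{full} for $v$ if
$|[v<k]\cap Q|\le\nu|Q|$. By \eqref{inv} and Lemma~\ref{L:DG}, if
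$k,\rho\le1$ and $Q$ is full for $v\in\V_1(Q)$, then
\begin{equation}\label{full}
v\ge\delta k\quad\text{ in }\bar z+Q_{k,\delta\rho}.
\end{equation}
Denote by $Q'\supset Q$ the translate of $Q_{k,\rho/\nu}$ with the same
center in space and the same initial time as $Q$.

\begin{lemma}\label{L:inter}
There is an integer $n_o\ge2$, depending only on the data, with
$Q_1'\subset Q_{n_o}$ and the following property. If
$v\in\V_{1/n_o}(Q_{n_o})$, and $Q_1$ is full for $v$ but $Q_1'$ is not, then
\[
\big|[n_o^{-1}\le v<1]\cap Q_{n_o}\big|\ge n_o^{-1}.
\]
\end{lemma}
\begin{proof}
Otherwise there is a counterexample $v_n$ for every large $n$. Along a
subsequence, $v_n\to v\in\V_0$, and $v(0)\ge\delta$ by \eqref{full}.
On a compact set $C\subset[v>0]$ one has $v_n>1/n$ for large $n$. Therefore
\begin{equation}\label{meas}
|[v_n<1]\cap C|\to0.
\end{equation}
So if $v(z)>0$, a fixed small box $z+Q_\rho$ is full for $v_n$ for all
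large $n$, and $v(z)\ge\delta$ by \eqref{full}. By Lemma~\ref{L:jump},
$v>0$ in $[t>0]$. Since $|Q_1'\cap[t\le0]|=\frac\nu2|Q_1'|$, it follows
from \eqref{meas} that $Q_1'$ is full for $v_n$ for large $n$, a contradiction.
\end{proof}

\begin{lemma}\label{L:cluster}
If $v_n\in\V_{1/n}(Q_n)$ and $v_n\to0$ in $X$, then $|[v_n=1]\cap Q_1|\to0$.
\end{lemma}
\begin{proof}
Fix $q\in\mathbb N$ and consider the levels $k_s=n_o^{-s}$, for $s=0,\dots,q$.
Let $r_n$ be the supremum of those $\rho\le1$ for which some box
$\bar z+Q_{k_s,\rho}$ meets $Q_1$ and is full for $v_n$; set $r_n=0$ if
there are none. Then $r_n\to0$. Otherwise, by \eqref{full}, a
subsequence of $v_n$ would be bounded away from zero in a fixed open set.
Take $n\ge n_o$ so large that $r_n\le\nu$ and that, for all these boxes,
\[
\bar z+Q_{k_s,n_o\rho}\subset D:=(-2,2)^{N+1}\subset Q_n.
\]

Fix $s<q$. By the differentiation theorem, almost every
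$z\in[v_n=1]\cap Q_1$ lies in a full box $Q=\bar z+Q_{k_s,\rho}$ with
$\rho\le1$. Among these, choose one for which $\rho$ exceeds half of its supremum.
The box $Q'$ contains $z$, and $2\rho\le\rho/\nu\le1$. Hence $Q'$ is not
full. By \eqref{inv} and Lemma~\ref{L:inter}, the box
$Q^*=\bar z+Q_{k_s,n_o\rho}$ satisfies
\[
|Q^*|\le\gm\,\big|[k_{s+1}\le v_n<k_s]\cap Q^*\big|.
\]
Applying the Vitali lemma to the boxes $Q^*$ gives
\[
|[v_n=1]\cap Q_1|\le\gm\,\big|[k_{s+1}\le v_n<k_s]\cap D\big|,
\]
with $\gm$ independent of $s$, $q$ and $n$. The sets on the right are
disjoint for $s=0,\dots,q-1$. Adding, we get
$\limsup|[v_n=1]\cap Q_1|\le\gm|D|/q$, and $q$ is arbitrary.
\end{proof}

\section{Propagation of Zeros}\label{S:zeros}
Order the indices $0,1,\dots,N$ as $i_1,\dots,i_{N+1}$, so that
$p_{i_1}\le\dots\le p_{i_{N+1}}$. Let $W_l$ be the span of
$e_{i_1},\dots,e_{i_l}$. Thus $W_0=\{0\}$ and $W_{N+1}=\rnn$.

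\begin{lemma}\label{L:ray}
Let $v\in\V_0$ and $v(0)=0$. Let $0\le l\le N$, $i=i_{l+1}$ and $s>0$. For
every $r>0$, the infimum of $v$ over the Euclidean $r$-neighborhood of
$W_l-se_i$ is zero.
\end{lemma}
\begin{proof}
Suppose that $v\ge c>0$ in that neighborhood. Let
$J_-=\{i_1,\dots,i_l\}$ and $J_+=\{i_{l+2},\dots,i_{N+1}\}$. For
$A>0$ and $\ep\in(0,1)$ set
\[
G=1-x_i-A\sum_{j\in J_+}|x_j|^m-\ep\sum_{j\in J_-}|x_j|^m,\qquad
\Omega=[G>0]\cap[x_i>-s].
\]
The set $\Omega$ is bounded and contains the origin. In $\overline\Omega$,
\[
G\le1+s,\qquad A|x_j|^m\le1+s\ \ (j\in J_+),\qquad
\ep|x_j|^m\le1+s\ \ (j\in J_-).
\]
We choose $A$, $\beta$, $\kappa$ in this order, independently of $\ep$.

Take $A$ so large that $v\ge c$ on $\overline\Omega\cap[x_i=-s]$.
Let $C$ be a bound for $|g_0'|$ in $\Omega$ if $0\in J_+$, and let $C=0$
otherwise. Take $\beta$ so large that $\lambda\beta-\ell\ge1+C$, and
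\[
(\lambda\beta-\ell)|g_j'|^{p_j}-\Lambda h_j\ge-\frac1{2N}
\quad\text{ in }\Omega,\ \text{ for }j\in J_+\setminus\{0\}.
\]
This is possible, since $h_j\to0$ as $x_j\to0$, and $g_j'\ne0$ for
$x_j\ne0$. Finally take $\kappa>0$ so small that
$\kappa e^{\beta(1+s)}\le\min\{c,1/\beta\}$.

The function $\vp=\kappa(e^{\beta G}-1)$ satisfies $\vp\le v$ on
$\partial\Omega$, and $\vp(0)>v(0)$. Hence $v-\vp$ has a minimum in
$\Omega$, where \eqref{basic} holds with $\kappa\beta\le\eta\le1$. We
estimate the terms of \eqref{basic} from above, assigning the index $0$ to $\eta g_0'$.

The terms with $j\in J_+\setminus\{0\}$ add up to at most
$\frac12\eta^{p_i-1}$, because $p_j\ge p_i$. If $i=0$, the term of index
$i$ is $-\eta=-\eta^{p_i-1}$. If $i\ge1$, it is at most
$-(1+C)\eta^{p_i-1}$. If $0\in J_+$, then $p_i\le2$, and the term of index
$0$ is at most $C\eta\le C\eta^{p_i-1}$.

For $j\in J_-\setminus\{0\}$, formula \eqref{hj} gives
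$h_j\le\gm\ep^{p_j/m}$. If $0\in J_-$, then $|g_0'|\le\gm\ep^{1/m}$. Here $\gm$
depends also on $s$. Altogether,
\[
0\le-\tfrac12(\kappa\beta)^{p_i-1}+\gm\ep^{\frac1m},
\]
which is false for small $\ep$.
\end{proof}

Lemma~\ref{L:ray} does not say where along $W_l-se_i$ the function is
small. The next lemma removes this indeterminacy. Translations act on
both components of a pair at once.

\begin{lemma}\label{L:trans}
Let $0\le l\le N+1$. Let $\C\subset\V_0\times\V_0$ be closed in $X\times X$
and invariant under translations by $W_l$. Let $I\subset\{1,2\}$ be non-empty,
and let $\bar z\in\rnn$. If some pair $(v^1,v^2)\in\C$ satisfies
$v^\iota(\bar z)=0$ for all $\iota\in I$, then some pair in $\C$ satisfies
$v^\iota=0$ on $\bar z+W_l$ for all $\iota\in I$.
\end{lemma}
\begin{proof}
For $l=0$ there is nothing to prove. Assume the statement for $l$, and
for all $\C$, $I$ and $\bar z$. Let $\C$ be invariant under $W_{l+1}$,
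and let $e=e_{i_{l+1}}$. After translating $\C$, we may take $\bar z=0$.
By the induction hypothesis, the set
\[
\C_0=\{(v^1,v^2)\in\C:\ v^\iota=0\text{ on }W_l\text{ for all }\iota\in I\}
\]
is not empty. Let $(\iota_n,s_n)$, for $n\ge1$, enumerate the couples of an
index in $I$ and a positive rational number, and set
\[
\C_n=\{(v^1,v^2)\in\C_{n-1}:\ v^{\iota_n}=0\text{ on }W_l-s_ne\}.
\]
All these sets are closed and invariant under $W_l$.

Suppose that $\C_{n-1}$ contains a pair $(v^1,v^2)$. Then
$v^{\iota_n}(0)=0$. By Lemma~\ref{L:ray} there are $\xi_h\in W_l$ and
$z_h\to-s_ne$ such that $v^{\iota_n}(\xi_h+z_h)\to0$. A limit point of
the translates $(v^1,v^2)(\xi_h+\cdot)$ lies in $\C_{n-1}$, and its
component of index $\iota_n$ vanishes at $-s_ne$. The induction hypothesis,
applied to $\C_{n-1}$, $\{\iota_n\}$ and $-s_ne$, shows that $\C_n$ is not empty.

By compactness, some pair $(v^1,v^2)$ lies in all the $\C_n$. Zero sets of
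functions in $X$ are closed, so $v^\iota=0$ on $W_l-se$ for all $s\ge0$
and $\iota\in I$. Any limit point of $(v^1,v^2)(\cdot-he)$, as
$h\to\infty$, belongs to $\C$ and has the required property on $W_{l+1}$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S:proof}
Let $\A_n$ be the set of pairs of functions $v^1,v^2\in\V_{1/n}(Q_n)$ such that
\[
\max\{v^1,v^2\}=1\quad\text{ a.e. in }Q_n.
\]

\begin{proposition}\label{P}
There is an integer $n_*\ge2$, depending only on the data, such that for
every pair in $\A_{n_*}$, one of the two components is at least $1/n_*$
throughout $Q_{1/n_*}$.
\end{proposition}
\begin{proof}
The sets $\A_n$ decrease. Let $\C$ be the intersection of their closures in
$X\times X$. Each element of $\C$ is the limit of a sequence whose $n$-th
term is in $\A_n$. Hence $\C\subset\V_0\times\V_0$ by Lemma~\ref{L:stab}, and
$(0,0)\notin\C$ by Lemma~\ref{L:cluster}. A fixed translation maps
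$\A_{n'}$ into $\A_n$ if $n'$ is large enough. So $\C$ is invariant under
all translations.

If the proposition were false, for each $n\ge2$ there would be a pair in
$\A_n$ both of whose components take values less than $1/n$ in $Q_{1/n}$.
A limit point of these pairs lies in $\C$, and both its components vanish at
the origin. Lemma~\ref{L:trans}, with $l=N+1$, then gives $(0,0)\in\C$, a
contradiction.
\end{proof}

Let $u$ be as in Theorem~\ref{T1}, and take $\ell=LM$. Translate a point of
$\mathcal K$ to the origin, and write $Q^-=Q\cap[t<0]$. Assume that
\begin{equation}\label{step}
k\le M,\qquad\rho\le R,\qquad\osc_{Q^-_{k,\rho}}u\le2k.
\end{equation}
Then $u$ is defined in $Q^-_{k,\rho}$, and $k\rho K\le1$. Let $\mu^-$ be the
infimum of $u$ over this box, and set
\[
U=k^{-1}\big(u\circ T_{k,\rho/n_*}-\mu^-\big)\quad\text{ in }Q^-_{n_*}.
\]
By \eqref{scale}, $U$ and $2-U$ are non-negative supersolutions with
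constants $(1/n_*,\ell)$. For $\sigma>0$, so are
\[
v^1=\min\Big\{1,U+\frac\sigma{|t|}\Big\},\qquad
v^2=\min\Big\{1,2-U+\frac\sigma{|t|}\Big\},
\]
because $\sigma/|t|$ increases for $t<0$. Both equal $1$ for
$-\sigma\le t<0$. Extended by $1$ to the rest of $Q_{n_*}$, they form a
pair in $\A_{n_*}$. One of the two alternatives of Proposition~\ref{P}
holds along a sequence $\sigma\to0$. Thus either $U$ or $2-U$ is at
least $1/n_*$ throughout $Q^-_{1/n_*}$, and
\[
\osc_{Q^-_{k,\rho/n_*^2}}u\le2\theta k,\qquad\theta=1-\frac1{2n_*}.
\]
The boxes decrease with $k$. Therefore \eqref{step} holds again, with
$(\theta k,\rho/n_*^2)$ in place of $(k,\rho)$.

Start from $k=M$ and $\rho=R$, and iterate. Let
$b=n_*^{-2}\theta^{\max\{2,\pmx\}}$. The box reached after $n$ steps
contains $Q^-_{M,b^nR}$, and the oscillation of $u$ on it is at most
$2M\theta^n$. With $\alpha=\ln\theta/\ln b$, it follows that
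\begin{equation}\label{decay}
\osc_{Q^-_{M,r}}u\le4M\Big(\frac rR\Big)^\alpha\quad\text{ for }0<r\le R.
\end{equation}
Given distinct $z,z'\in\mathcal K$, take as origin the one with the larger
time, and let $r=d(z,z')$. If $r\le R$, both points lie in the closure of
$Q^-_{M,r}$, and \eqref{decay} applies. If $r>R$, the estimate is trivial.\qed

\section{Equations in Divergence Form}
For $\ep>0$, let $\W_\ep(\Omega)$ be the set of $v\in X$ that, in $\Omega$,
coincide with their essential lower limit $v_*$ and are weak
supersolutions of some equation \eqref{div}. The coefficients are required to satisfy
the inequalities \eqref{divstruct} with $L=\ell$ and $\omega(1)\le\ep$.
The minimum of a weak supersolution and a constant is a weak
supersolution, by the usual truncation argument \cite[Chapter~II]{DB}.
Hence \eqref{inv} holds for these classes. Define $\V_0$ with
\[
\lambda=(\pmn-1)C_o,\qquad\Lambda=(\pmx-1)C_1,\qquad m=2+\pmn'.
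\]
Besides \eqref{inv}, the proof of Proposition~\ref{P} used only two properties
of the classes $\V_\ep$ with $\ep>0$, namely Lemmas~\ref{L:stab} and
\ref{L:DG}. We verify both for $\W_\ep$. Test functions involving $v$ are
justified by mollification in time.

\begin{lemma}\label{L:DGw}
Let $v$ be a weak supersolution of \eqref{div} in $Q_1$, with $0\le v\le1$,
and let $k<k'\le2$. There is $\nu>0$, depending only on
$\{N,p_j,C_o,C_1\}$ and $k'-k$, such that
$|[v<k']\cap Q_1|\le\nu|Q_1|$ implies $v\ge k$ a.e. in
$(-\frac12,\frac12)^{N+1}$.
\end{lemma}
\begin{proof}
Let $k_n=k+2^{-n}(k'-k)$, let $D_n$ be the cube of half-edge
$\frac12(1+2^{-n})$ about the origin, and let $Y_n=|[v<k_n]\cap D_n|$. Set
$P=\max\{2,\pmx\}$. Let $\zeta$ be the $P$-th power of a standard cutoff
function in $D_n$, equal to $1$ on $D_{n+1}$. Testing with
$f=(k_n-v)_+\zeta$ and using Young's inequality gives
\begin{equation}\label{energy}
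\operatorname*{ess\,sup}_t\int(k_n-v)_+^2\zeta\,dx
+\sum_{j=1}^N\iint_{[v<k_n]}|v_{x_j}|^{p_j}\zeta\,dx\,dt\le\gm2^{nP}Y_n.
\end{equation}
Since $|s|\le1+|s|^{p_j}$, the same bound holds for $\iint|Df|$. By the
inequalities of H\"older and Sobolev,
\[
(k_n-k_{n+1})^{\frac{N+2}N}Y_{n+1}\le\iint f^{\frac{N+2}N}
\le\gm\Big(\iint|Df|\Big)\Big(\operatorname*{ess\,sup}_t\int f^2\Big)^{\frac1N}
\le\gm\big(2^{nP}Y_n\big)^{1+\frac1N}.
\]
Hence $Y_n\to0$ if $Y_0$ is small enough.
\end{proof}

This gives Lemma~\ref{L:DG} for $\W_1(Q_1)$. Applied in small boxes
$z+Q_\rho$ about Lebesgue points, it also shows that $v=v_*$ a.e. for
every weak supersolution with values in $[0,1]$. This last argument is
taken from \cite{L}.

\begin{lemma}
Every limit point of a sequence $v_n\in\W_{1/n}(Q_n)$ belongs to $\V_0$.
\end{lemma}
\begin{proof}
Let $v_n\to v$ along a subsequence, and suppose that $v\notin\V_0$. As in
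Lemma~\ref{L:stab}, there are an admissible $\vp$ and a closed cube $D$
about a point $\bar z$, with edge at most $1$, such that
\[
v(\bar z)=\vp(\bar z),\qquad v>\vp\ \text{ in }D\setminus\{\bar z\},\qquad
\Pp_\ell\vp\le-c<0\ \text{ in }D,
\]
and the fluxes $|\vp_{x_j}|^{p_j-2}\vp_{x_j}$ are $C^1$ in $D$. For some
$\sigma\in(0,1)$ and all large $n$, the function $f_n=\vp+\sigma-v_n$ is
less than $-\sigma$ in a fixed neighborhood of $\partial D$ in $D$.

Let $a_j$ be the coefficients of the equation for $v_n$, and let $\bar a_j$
be $a_j$ with $x_j$ frozen at $\bar x_j$. Then
$\bar a_j(x,t,\vp+\sigma)$ is Lipschitz in $x_j$, with derivative at most
$\ell|\vp_{x_j}|$ in modulus. Therefore
\[
\vp_t-\sum_{j=1}^N\big(\bar a_j(x,t,\vp+\sigma)
|\vp_{x_j}|^{p_j-2}\vp_{x_j}\big)_{x_j}\le\Pp_\ell\vp\le-c.
\]
Subtract the inequality for $v_n$, and test with $\chi(f_n)$, where
\[
\chi(s)=\min\Big\{1,\frac{\ln\max\{1,s/\tau^2\}}{\ln(1/\tau)}\Big\},
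\qquad0<\tau<1.
\]
The term with the time derivative integrates to zero. We use the
monotonicity of $s\mapsto|s|^{p_j-2}s$, and the bound
$|\bar a_j(x,t,\vp+\sigma)-a_j(x,t,v_n)|\le\frac1n+\ell|f_n|$. This gives
\[
c\,|[f_n>\tau]\cap D|
\le C\iint_D\Big(\frac1n+\ell|f_n|\Big)\chi'(f_n)|Df_n|
\le\frac{C}{\ln(1/\tau)}\Big(\frac1{n\tau^2}+\ell\Big)\iint_D|Df_n|,
\]
with $C$ independent of $n$ and $\tau$. The last integral is bounded
uniformly in $n$, by \eqref{energy} at the level $2$. Letting $n\to\infty$,
and then $\tau\to0$, shows that $(f_n)_+\to0$ in measure in $D$.

Hence, in a fixed small box $\bar z+Q_\rho$, the measure of
$[v_n<v(\bar z)+\frac12\sigma]$ tends to zero. By Lemma~\ref{L:DGw},
$v_n\ge v(\bar z)+\frac14\sigma$ in a fixed neighborhood of $\bar z$, for
large $n$. This contradicts $v_n\to v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\ell=LM$. By the two lemmas, Proposition~\ref{P} holds with
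$\W_{1/n}$ in place of $\V_{1/n}$. Choose a positive
$R\le{\bf p}\text{-}\dist(\mathcal K;\Gamma)$ so small that
$\omega(MR^{1/p_j})\le1/n_*$ for $j=1,\dots,N$. Define $v^1,v^2$ as in
Section~\ref{S:proof}, using essential infima and oscillations. They are
weak supersolutions of equations of the form \eqref{div}. Adding
$\sigma/|t|$ only shifts the last argument of the coefficients by a
function of $t$, and so preserves \eqref{divstruct}. Hence the essential lower
limits of $v^1$ and $v^2$ belong to $\W_{1/n_*}(Q_{n_*})$, and their maximum is $1$
almost everywhere. The iteration then gives \eqref{decay} for the essential
oscillation, at every point of $\mathcal K$. Since $\mathcal K$ is
arbitrary, $u$ has a locally H\"older continuous representative.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} P. Bousquet and L. Brasco, \emph{Lipschitz regularity for
orthotropic functionals with nonstandard growth conditions},
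Rev. Mat. Iberoam. \textbf{36} (2020), 1989--2032.

\bibitem{BK} S.-S. Byun and H. Kim, \emph{Harnack inequality for anisotropic
fully nonlinear equations with nonstandard growth}, arXiv:2604.07783 (2026).

\bibitem{Ca} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds
with nonnegative curvature}, Comm. Pure Appl. Math. \textbf{50} (1997), 623--665.

\bibitem{CGS} S. Ciani, M. Galeotti and I. Skrypnik, \emph{The weak Harnack
inequality and the rigidity of the anisotropic Trudinger's equation},
arXiv:2607.26695 (2026).

\bibitem{CMV} S. Ciani, S. Mosconi and V. Vespri, \emph{Parabolic Harnack
estimates for anisotropic slow diffusion}, J. Anal. Math. \textbf{149}
(2023), 611--642.

\bibitem{De} F. Demengel, \emph{Regularity properties of viscosity solutions
for fully nonlinear equations on the model of the anisotropic
$\vec p$-Laplacian}, Asymptot. Anal. \textbf{105} (2017), 27--43.

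\bibitem{DB} E. DiBenedetto, \emph{Degenerate Parabolic Equations},
Springer, New York, 1993.

\bibitem{DGV} E. DiBenedetto, U. Gianazza and V. Vespri, \emph{Remarks on
local boundedness and local H\"older continuity of local weak solutions to
anisotropic $p$-Laplacian type equations}, J. Elliptic Parabol. Equ.
\textbf{2} (2016), 157--169.

\bibitem{F} H. Federer, \emph{Geometric Measure Theory}, Springer, New York, 1969.

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur, \emph{Harnack
inequality for kinetic Fokker--Planck equations with rough coefficients and
application to the Landau equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)
\textbf{19} (2019), 253--295.

\bibitem{KS} N.V. Krylov and M.V. Safonov, \emph{A certain property of
solutions of parabolic equations with measurable coefficients},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 161--175.

\bibitem{L} N. Liao, \emph{Regularity of weak supersolutions to elliptic and
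parabolic equations: lower semicontinuity and pointwise behavior},
J. Math. Pures Appl. \textbf{147} (2021), 179--204.

\bibitem{M} P. Marcellini, \emph{Regularity and existence of solutions of
elliptic equations with $p,q$-growth conditions}, J. Differential Equations
\textbf{90} (1991), 1--30.

\bibitem{OS} M. Ohnuma and K. Sato, \emph{Singular degenerate parabolic
equations with applications to the $p$-Laplace diffusion equation},
Comm. Partial Differential Equations \textbf{22} (1997), 381--411.

\bibitem{RW} R.T. Rockafellar and R.J.-B. Wets, \emph{Variational Analysis},
Springer, Berlin, 1998.

\bibitem{S} O. Savin, \emph{Small perturbation solutions for elliptic
equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{W} Y. Wang, \emph{Small perturbation solutions for parabolic
equations}, Indiana Univ. Math. J. \textbf{62} (2013), 671--697.
\end{thebibliography}
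\end{document}
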